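# Monodromy determines the generic Newton polygon at almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a smooth projective family be defined over a number field. We prove that every subfamily with the same connected monodromy group has the same generic Newton polygon modulo all but finitely many primes. Families with full symplectic or orthogonal monodromy are generically ordinary at almost all primes, and the ordinarity conjecture holds for the cohomology of any family whose variation of Hodge structure is rigid. For toric exponential sums, we prove that the ordinary primes of any lattice polytope are, up to a finite set, the primes that split completely in an abelian number field.

## 1. Introduction

Adolphson and Sperber [AS12] showed that a toric exponential sum has exactly one $p$-adic unit root, and expressed it through a solution of the $A$-hypergeometric system. That settles the first slope of the Newton polygon. The larger problem is to determine all the slopes of the general member of a family as $p$ varies. We approach it by showing that the differential equations force the existence of unit roots in suitably normalized exterior powers.

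### Notation

Let $K\subset\mathbb C$ be a number field. A *family* is a smooth projective morphism $f:X\to S$ of pure relative dimension, with $S$ smooth and geometrically connected over $K$. Fix a degree $w$.

Let $\mathbb H$ be either $R^wf_*\mathbb Q$ or its *variable part*, the monodromy-stable complement of the invariants. Its *monodromy group* $\mathbf G$ is the Zariski closure of the image of $\pi_1(S(\mathbb C),s)$ in $GL(\mathbb H_s\otimes\mathbb C)$.

"Almost all" means all but finitely many. For almost all places $v$ of $K$ we can reduce the family modulo $v$. Let $\mathrm{GNP}_v$ be the Newton polygon of the degree $w$ crystalline cohomology of the geometric generic fibre of the reduction. For the variable part, delete the slopes of the invariant part, which are constant (Lemma 2.2).

The polygon $\mathrm{GNP}_v$ is attained on a dense open set of fibres [Ka79]. It lies on or above the Hodge polygon $\mathrm{HP}$ and has the same endpoints [Ma73]. We call $v$ *ordinary* if $\mathrm{GNP}_v=\mathrm{HP}$.

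### Previous results

Generic Newton polygons are known for particular large families. These include complete intersections (Illusie [Il90]) and Shimura varieties of PEL and Hodge type (Wedhorn [We99], Wortmann [Wo13]). Such results give no information about a prescribed subfamily.

The ordinarity conjecture, which goes back to Serre, predicts a Zariski dense set of ordinary reductions for every smooth projective variety in characteristic zero (see [MS11]). It is known in special cases such as elliptic curves, abelian surfaces [Og82, Sa16] and K3 surfaces [BZ09].

Even for one-parameter families of curves with large monodromy, generic ordinarity has been proved family by family. Katz conjectured in 2018 that $y^2=x^d-dx+t$ is generically ordinary for all $p$ above a bound quadratic in $d$. Zhu [Zh26] proved this in 2026 by computing with the Hasse–Witt determinant; see also [GO26].

For exponential sums, let $\Delta\subset\mathbb R^n$ be an $n$-dimensional lattice polytope containing $0$. Let $\mathrm{wt}$ be its weight function on the lattice points of the cone $\mathbb R_{\ge0}\Delta$, and let $D$ be the least common denominator of the weights. The slopes of $\mathrm{HP}(\Delta)$ are the exponents, counted with multiplicity, in
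$$(1-z)^n\sum_u z^{\mathrm{wt}(u)}.$$
Let $\mathrm{GNP}(\Delta,p)$ be the Newton polygon of the $L$-function of a general Laurent polynomial over $\overline{\mathbb F}_p$ with Newton polytope $\Delta$.

Adolphson and Sperber [AS89] proved $\mathrm{GNP}(\Delta,p)\ge \mathrm{HP}(\Delta)$ and conjectured equality for $p\equiv1\pmod D$. Wan [Wa93, Wa04] disproved this in general, and proved equality for large $p\equiv1$ modulo some integer $D^*(\Delta)$. He conjectured that the ordinary primes form congruence classes up to a finite set (see [Wa08] for hypersurfaces).

Zhu's preprint [Zh12] gives convergence $\mathrm{GNP}(\Delta,p)\to\mathrm{HP}(\Delta)$ under a semigroup generation hypothesis. It also gives ordinarity at large $p$ for hypersurfaces whose polytope has a unimodular triangulation. Ren [Re26] proves convergence of the slopes below $1$ for every $\Delta$.

### New results

**Theorem A.** Let $S'\to S$ be a morphism of smooth geometrically connected $K$-varieties. Suppose that the monodromy groups of $R^wf_*\mathbb Q$ on $S$ and on $S'$ have the same identity component. Then $X/S$ and $X\times_SS'/S'$ have the same $\mathrm{GNP}_v$ for almost all $v$.

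Call $\mathbb H$ *rigid* if every endomorphism of the local system $\mathbb H_{\mathbb C}$ has Hodge type $(0,0)$. This holds, for example, if $\mathbb H_{\mathbb C}$ is irreducible.

**Theorem B.**

1. If $\mathbb H$ is rigid, then after a finite extension of $K$ almost every place of degree one is ordinary. In particular, the ordinary places then have density one, and the closed points of an integral model of $S$ where the Newton and Hodge polygons agree are Zariski dense.
2. If $\mathbf G^0$ is the full symplectic group of $\mathbb H_s\otimes\mathbb C$, or the full special orthogonal group with $\operatorname{rank}\mathbb H\ge3$, then almost every place is ordinary.

The extension in (1) is needed: the Picard curves $y^3=\text{quartic}$ are never ordinary at $p\equiv2\pmod 3$.

**Corollary.**

(a) Every family of curves or abelian varieties with monodromy group $Sp_{2g}$ is generically ordinary at almost all places.

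(b) The vanishing cohomology of any Lefschetz pencil on any smooth projective variety over $K$ is generically ordinary at almost all places.

(c) Consider a Shimura variety of Hodge type with $\mathbb Q$-simple adjoint group. Every positive-dimensional Hodge generic subvariety defined over $\overline{\mathbb Q}$ generically has the $\mu$-ordinary Newton polygon at almost all places.

For a polytope $\Delta$ as above, let $I$ be the least common multiple of the exponents of the finite groups
$$(\mathbb Z^n\cap\mathbb R\delta)\big/\langle\delta\cap\mathbb Z^n\rangle,$$
where $\delta$ runs over the faces of $\Delta$ not containing $0$. Note that $D$ divides $I$.

**Theorem C.** There is an abelian number field $E_\Delta\supseteq\mathbb Q(\zeta_D)$, unramified at every prime not dividing $I$, such that for all sufficiently large $p$,
$$\mathrm{GNP}(\Delta,p)=\mathrm{HP}(\Delta)\iff p\text{ splits completely in }E_\Delta .$$
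Thus the large ordinary primes are those lying in a certain subgroup of $(\mathbb Z/I^k\mathbb Z)^\times$, for some $k\ge 1$. If $I=1$, every sufficiently large prime is ordinary.

This proves Wan's conjecture on congruence classes. It also gives generic ordinarity at all large $p$ for toric hypersurfaces with Newton polytope $Q$, provided the lattice points of each face of $Q$ generate the affine lattice of that face. To see this, take $\Delta=\operatorname{conv}(0,\{1\}\times Q)$. All normal and all very ample polytopes satisfy the hypothesis.

Wan [Wa08] further conjectures ordinarity for large $p\equiv1$ modulo a semigroup exponent $I_\infty(Q)$, which is a multiple of $I$. Theorem C proves this when $I=1$. In general it proves it only with the modulus replaced by a power. Throughout, we give no explicit bound for the exceptional primes.

### Method

The image of Frobenius modulo $p$ is horizontal. For large $p$, a nonzero horizontal section of an irreducible connection cannot lie in a proper step of the Hodge filtration. So the normalized Frobenius can be iterated indefinitely modulo $p$ without vanishing, and a unit root exists. We apply this to the irreducible constituents of all exterior powers.

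The use of differential equations to control Hasse invariants goes back to Igusa [Ig58] and was developed by Ogus [Og01]. The passage to exterior powers is standard [Ka79]. The torsion-freeness device in §4 is Serre's.

## 2. Preliminaries

We regard polygons as convex functions, so $N(r)$ is the sum of the $r$ smallest slopes of $N$. If $N$ has slopes $a_i$, put
$$\widehat N(c)=\sum_i\max(c-a_i,0)=\max_x\,(cx-N(x)).$$
This transform determines $N$, is additive under union of slopes, and reverses inequalities between polygons of the same length. Hence:

**(P)** If $N_i\ge N_i'$ for all $i$, and the unions of their slopes agree, then $N_i=N_i'$ for all $i$.

### Hodge theory

We may enlarge $K$ and shrink $S$. This changes neither $\mathbf G$ nor, for almost all $v$, the polygon $\mathrm{GNP}_v$. So fix $s\in S(K)$, and assume that $S$ is affine with étale coordinates $t_1,\dots,t_d$ vanishing at $s$. We also assume that the finitely many filtered bundles used below have bases adapted to their filtrations.

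Let $(H,\nabla,F)$ be the de Rham realization of $\mathbb H$ over $K$. We use the following facts from [De71, §4], together with regularity of $\nabla$.

**(H1)** The group $\mathbf G^0$ is semisimple. The horizontal tensors of $H_{\mathbb C}$ correspond to the $\mathbf G$-invariant tensors of its fibre at $s$.

**(H2)** Let $Y\to S$ be a family and $\overline Y$ a smooth projective compactification of $Y$. The monodromy invariants in $H^*(Y_s)$ are the image of $H^*(\overline Y)$. In particular, invariant tensors form a Hodge structure independent of $s$.

Fix $r$ with $0\le r\le\operatorname{rank}H$. Put $U=\bigwedge^rH$, and let $\mathcal E$ be the semisimple $K$-algebra of horizontal endomorphisms of $U$. The next lemma is a form of [De87, 1.13].

**Lemma 2.1.** After enlarging $K$, there is an isomorphism of filtered connections
$$U\cong\bigoplus_\alpha P_\alpha\otimes_KM_\alpha .$$
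Here the $M_\alpha$ are filtered vector spaces, and the $P_\alpha$ are filtered connections with
$$F^0P_\alpha=P_\alpha\ne F^1P_\alpha .$$
The underlying connections of the $P_\alpha$ are geometrically irreducible and pairwise non-isomorphic. In particular, $\mathcal E=\prod_\alpha\operatorname{End}(M_\alpha)$.

*Proof.* The Hodge grading is an action of $\mathbb G_m$ on the algebra $\mathcal E_{\mathbb C}$. It is inner on each simple factor. So $\mathcal E_{\mathbb C}$ has a basis of matrix units $e^\alpha_{ij}$ satisfying
$$e^\alpha_{ij}F^mU\subset F^{m+a^\alpha_i-a^\alpha_j}U$$
for some integers $a_i^\alpha$. With these integers fixed, such bases are the points of a $K$-variety. Hence one exists over a finite extension.

The idempotents $e_{ii}^\alpha$ decompose $U$ as a filtered connection. The maps $e_{i1}^\alpha$ identify the summands belonging to a given $\alpha$, up to shifts of filtration. Take $P_\alpha=e^\alpha_{11}U$, with its filtration shifted to begin in degree $0$. ∎

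### Frobenius

For almost all $v\mid p$ we have $\mathcal O_v=W(\kappa)$, and the completion of an integral model of $S$ at the reduction of $s$ is
$$R=\mathcal O_v[[t_1,\dots,t_d]].$$
Let $\sigma$ be the Frobenius lift with $\sigma(t_i)=t_i^p$. Let $\Omega$ be an algebraic closure of the fraction field of $\kappa[[t]]$, and let $R\to W(\Omega)$ be the $\sigma$-equivariant lift of $R\to\Omega$.

First take $\mathbb H=R^wf_*\mathbb Q$. Crystalline cohomology gives a $\sigma$-linear map $\phi:H_R\to H_R$. Its slopes over $W(\Omega)$, which we call the *generic slopes*, are those of $\mathrm{GNP}_v$. Write $\phi_s$ for its specialization at $t=0$. With $\nabla_i=\nabla_{\partial/\partial t_i}$, horizontality reads
$$\nabla_i\phi=p\,t_i^{p-1}\phi\nabla_i. \tag{2.1}$$

Call a semilinear map of filtered modules *strongly divisible* if, for an adapted basis $(\mathbf b_j)$ with filtration degrees $n_j$, the vectors $p^{-n_j}\phi(\mathbf b_j)$ form a basis of the target lattice.

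Mazur's theorem ([Ma73], [BO78, §8]) gives this property for $H^w$ of a smooth projective scheme over the Witt vectors of a perfect field, when its Hodge cohomology is torsion-free and $p>w+1$. It follows that $\phi$ is strongly divisible on $H_R$ for almost all $v$. Indeed, divisibility can be checked in $W(\Omega)$, since $R\cap p^iW(\Omega)=p^iR$, and the basis property can then be checked at $t=0$.

Strong divisibility passes to exterior powers and to $\phi$-stable filtered direct summands. It implies that the Newton polygon lies on or above the Hodge polygon.

**Lemma 2.2.** Fix a tensor space $H^{\otimes a}\otimes H^{\vee\otimes b}$. For almost all $v$, the $K_v$-span of its horizontal sections over $S$ is stable under $\phi$.

Consequently, the invariant and variable parts are $\phi$-stable. For either choice of $\mathbb H$, conjugation by $\phi$ preserves $\mathcal E\otimes K_v$ and agrees there with conjugation by $\phi_s$.

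*Proof.* By Künneth and Poincaré duality, the tensor space is, up to a Tate twist, a summand of the cohomology of a fibre power $Y$ of $X/S$. Choose $\overline Y$ as in (H2). For almost all $v$, the map $Y_s\to\overline Y$ extends to smooth projective models. Its image in de Rham cohomology is therefore $\phi_s$-stable.

Over $K_v[[t]]$, trivialize $H$ by its formal horizontal sections. By (2.1), $\phi$ becomes $\phi_s\otimes\sigma$, while horizontal tensors become constant. This proves the first assertion and the assertion about $\mathcal E$. Finally, the variable part is the annihilator of the invariants in $H^\vee$. ∎

From now on either choice of $\mathbb H$ is allowed. In both cases $\phi$ is horizontal and strongly divisible on $U_R$.

## 3. The unit root theorem

**Lemma 3.1.** For almost all $v$, no nonzero horizontal element of $P_\alpha\otimes\kappa[[t]]$ lies in $F^1$.

*Proof.* Choose a nonzero linear form $\xi$ on $P_\alpha$ that vanishes on $F^1P_\alpha$. The iterated derivatives of $\xi$ span a nonzero subconnection of $P_\alpha^\vee$. By irreducibility they span $P_\alpha^\vee$.

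Thus each vector of a basis of $P_\alpha^\vee$ is a finite $\mathcal O(S)$-linear combination of derivatives of $\xi$. These finitely many identities reduce modulo almost every $v$.

Now let $x$ be horizontal with $\xi(x)=0$. Differentiating repeatedly shows that every derivative of $\xi$ kills $x$. Hence $x=0$. ∎

Put $M=\bigoplus_\alpha M_\alpha$. An adapted $K$-basis defines a lattice in $M\otimes K_v$, and any two choices give the same lattice for almost all $v$.

**Theorem 3.2.** The following hold for almost all $v$.

1. There is a strongly divisible $\sigma$-linear operator $\phi_M$ on $M\otimes K_v$ that permutes the summands $M_\alpha\otimes K_v$ and induces the same conjugation on $\mathcal E\otimes K_v$ as $\phi_s$.
2. Let $\phi_M$ be any such operator, and let $e\ne0$ be an idempotent of $\mathcal E\otimes K_v$ commuting with $\phi_s$. Then the least generic slope of $eU$ equals the least slope of $\phi_M$ on $e(M\otimes K_v)$.

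In particular, $\mathrm{GNP}_v(r)$ is the least slope of $\phi_M$.

*Proof.* By Lemma 2.2, conjugation by $\phi$ permutes the simple factors of $\mathcal E\otimes K_v$, say by $\alpha\mapsto\tau\alpha$. By Skolem–Noether it is induced by $\sigma$-linear bijections
$$\phi_M:M_\alpha\otimes K_v\to M_{\tau\alpha}\otimes K_v,$$
each unique up to a scalar. The commutant of $\operatorname{End}(M_\alpha)$ acts only on the other tensor factor, so
$$\phi=\phi_P\otimes\phi_M$$
for $\sigma$-linear maps $\phi_P:P_{\alpha,R}[1/p]\to P_{\tau\alpha,R}[1/p]$. These satisfy (2.1), because $\phi_M$ is constant.

Write the matrices of $\phi_P$ and $\phi_M$ in adapted bases, and divide each column by $p$ raised to its filtration degree. Call the resulting matrices $A$ and $B$. Strong divisibility of $\phi$ says that $A\otimes B$ is invertible over $R$.

Rescale $\phi_M$ so that $B$ is integral and has a unit entry. Then $A$ is integral too. Taking determinants shows that both are invertible. This proves (1). Any other operator as in (1) differs from this one by a unit on each $M_\alpha$, so its $\phi_P$ is also strongly divisible.

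Because the filtration on $P_\alpha$ begins in degree $0$, the map $\phi_P$ is integral. Modulo $p$ it is given by
$$\phi_P\Big(\sum_jx_j\mathbf b_j\Big)=\sum_{n_j=0}x_j^p\,\phi_P(\mathbf b_j).$$
The vectors $\phi_P(\mathbf b_j)$ on the right are part of a basis. So the kernel of $\phi_P$ on $P_\alpha\otimes\kappa[[t]]$ is exactly $F^1$. By (2.1), every element of its image is horizontal.

Suppose $x\notin F^1$. Then $\phi_P(x)$ is nonzero and horizontal, so Lemma 3.1 gives $\phi_P(x)\notin F^1$. By induction, no iterate of $\phi_P$ kills $x$ modulo $p$.

Let $c$ be the order of $\tau$. The operator $\phi_P^c$ on $P_\alpha\otimes W(\Omega)$ is integral and is not nilpotent modulo $p$. Its least slope is therefore $0$. On $P_\alpha\otimes eM_\alpha$ we have $\phi^c=\phi_P^c\otimes\phi_M^c$, and slopes add under tensor products. This proves (2).

Finally, the least generic slope of $\bigwedge^rH$ is $\mathrm{GNP}_v(r)$. ∎

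**Proof of Theorem A.** Replace $S$ by the finite étale cover on which the monodromy group becomes $\mathbf G^0$, and $S'$ by a component of the pullback of that cover. This does not change the generic Newton polygons, and the two monodromy groups are now equal.

After enlarging $K$, choose $s'\in S'(K)$ with image $s$. The pullbacks of the $P_\alpha$ remain irreducible and pairwise non-isomorphic. So the decomposition of Lemma 2.1 pulls back to such a decomposition on $S'$.

The two families thus have the same $M$, $\mathcal E$ and $\phi_s$. We may use the same $\phi_M$ for both. Theorem 3.2, applied for each $r$, gives the result. ∎

In many cases the slopes of $\phi_M$ can be read off. Call a decomposition $1=\sum_\lambda e_\lambda$ into nonzero orthogonal idempotents of $\mathcal E$ *pure* if each $e_\lambda$ lies in one simple factor and every element of $e_\lambda\mathcal Ee_\lambda$ preserves $F$. Let $m_\lambda$ be the least Hodge slope of $e_\lambda U$. Then $\mathrm{HP}(r)=\min_\lambda m_\lambda$.

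**Corollary 3.3.** Fix a pure decomposition. The following holds for almost all $v$. Suppose that $\phi_se_\lambda\phi_s^{-1}=e_{\tau\lambda}$ for a permutation $\tau$. Then
$$\mathrm{GNP}_v(r)=\min_{O}\ \frac1{|O|}\sum_{\lambda\in O}m_\lambda, \tag{3.1}$$
where $O$ runs over the orbits of $\tau$. Moreover, if $v$ is ordinary, then $m_{\tau\lambda}=m_\lambda$ for every $\lambda$.

*Proof.* The decomposition $M=\bigoplus e_\lambda M$ respects the filtration. Every endomorphism of $e_\lambda M$ preserves its filtration, so that filtration has a single jump. The jump is at $m_\lambda$.

By strong divisibility, $p^{-m_\lambda}\phi_M$ maps the lattice of $e_\lambda M$ bijectively to that of $e_{\tau\lambda}M$. Hence all slopes on $\bigoplus_{\lambda\in O}e_\lambda M$ equal the average of the $m_\lambda$ over $O$. By Theorem 3.2, this average is the least generic slope of $U_O=\bigoplus_{\lambda\in O}e_\lambda U$. This gives (3.1).

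If $v$ is ordinary, the Newton and Hodge polygons of $U$ agree. By (P), they agree for each $U_O$. So the average of the $m_\lambda$ over $O$ equals their minimum. ∎

## 4. Proofs of Theorem B and the Corollary

Let $\mu$ be the operator on $H_s\otimes\mathbb C$ that acts by $i$ on $H^{i,w-i}$.

The reductive group $\mathbf G$ is the pointwise stabilizer of its invariant tensors. By (H2), the one-parameter group generated by $\mu$ preserves the spaces of invariant tensors, so it normalizes $\mathbf G$. Differentiating gives $\mu-g\mu g^{-1}\in\operatorname{Lie}\mathbf G$ for all $g\in\mathbf G$. Complete reducibility now yields
$$\mu=\mu_1+\mu_2,\qquad \mu_1\in\operatorname{Lie}\mathbf G,\quad\mu_2\in\operatorname{End}_{\mathbf G}(H_s\otimes\mathbb C). \tag{4.1}$$

**Proof of B(1).** After enlarging $K$, let $H=\bigoplus H_i$ be the geometric isotypic decomposition. By rigidity, $\mu$ commutes with $\operatorname{End}_{\mathbf G}(H_s\otimes\mathbb C)$, and so does $\mu_1$. Hence $\mu_2$ is central in that algebra, and is a scalar on each $H_i$.

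Decompose
$$U=\bigoplus_{\mathbf r}U_{\mathbf r},\qquad U_{\mathbf r}=\bigotimes_i\textstyle\bigwedge^{r_i}H_i,\qquad\sum_i r_i=r.$$
Let the $e_\lambda$ be the projectors onto the nonzero intersections $U_{\mathbf r}\cap(P_\alpha\otimes M_\alpha)$. On $U_{\mathbf r}$, the operator $\mu$ acts as $\mu_1$ plus a scalar. It therefore commutes with $e_\lambda\mathcal Ee_\lambda$. So this decomposition is pure.

Choose a Galois-stable lattice in $H^w_{\text{ét}}(X_{\bar s},\mathbb Q_3)$. Enlarge $K$ so that Galois acts trivially on it modulo $3$. At good places prime to $3$, the Frobenius eigenvalues then lie in $1+3\overline{\mathbb Z}_3$. This group is torsion-free.

Let $v$ have degree one, so that $\phi_s$ is linear. By Katz–Messing [KM74], the crystalline and $3$-adic characteristic polynomials agree. Hence the eigenvalues of $\phi_s$ generate a torsion-free group. In particular, conjugation by $\phi_s$ on $\operatorname{End}(H_s)$ or $\operatorname{End}(U_s)$ has no nontrivial root of unity as an eigenvalue.

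By Lemma 2.2, this conjugation permutes the isotypic projectors of $H$ and those of $U$. A nontrivial permutation would have such an eigenvalue. So it fixes all these projectors, and hence every $e_\lambda$. Formula (3.1) gives $\mathrm{GNP}_v(r)=\mathrm{HP}(r)$ for every $r$. ∎

**Proof of B(2).** Here $H$ is irreducible, hence rigid. By the preceding proof, the isotypic projectors of $U$ form a pure decomposition.

In the symplectic case, the invariant alternating form and its inverse each span a $\phi$-stable line, by Lemma 2.2. So $\phi$ preserves the summands of the Lefschetz decomposition of $\bigwedge^rH$. These are the isotypic components. Thus $\tau$ is trivial, and (3.1) gives the result.

In the orthogonal case, let $N=\operatorname{rank}H$. The representation $\bigwedge^r$ is irreducible unless $2r=N$. So (3.1) gives $\mathrm{GNP}_v(r)=\mathrm{HP}(r)$ whenever $2r\ne N$.

Suppose $2r=N$. The polarization is symmetric, so $w$ is even. If $h^{w/2,w/2}$ were zero, Griffiths transversality would make $F^{w/2}=F^{w/2+1}$ a proper nonzero subconnection. Hence $h^{w/2,w/2}\ge2$, and $\mathrm{HP}$ is linear on $[r-1,r+1]$. Convexity of $\mathrm{GNP}_v$ gives equality at $r$ too. ∎

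**Proof of the Corollary.** Part (a) is a case of B(2).

For (b), the vanishing cohomology is the variable part. If nonzero, it is absolutely irreducible, and $\mathbf G$ is the full symplectic group, the full orthogonal group, or finite [De80, §4.4]. The group $O(2)$ is excluded by (H1), so B(2) covers the infinite cases. In the finite case, (4.1) shows that $\mu$ is scalar. Then $\mathrm{HP}$ is a line segment and must equal $\mathrm{GNP}_v$.

For (c), pass to a neat level and to the smooth locus of the subvariety. Its connected monodromy group is nontrivial, and is normal in the derived generic Mumford–Tate group [An92]. By simplicity it is that whole group. The same holds for the ambient component of the Shimura variety. Now apply Theorem A and the density of the $\mu$-ordinary locus [Wo13]. ∎

## 5. A reciprocity law for ordinary primes

We use André's semisimple category of motives over $\overline{\mathbb Q}$ [An96]. Its morphisms are the motivated cycles, which are built from algebraic cycles and inverses of hard Lefschetz isomorphisms. We need three properties.

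- A motivated cycle is defined over a number field, and Galois acts on motivated cycles compatibly with their étale and de Rham realizations.
- Once $K$ is large enough to define the data used to build it, a motivated endomorphism commutes with crystalline Frobenius at almost all places. This follows from the corresponding property of algebraic cycles and Lefschetz operators.
- Every Hodge class in the tensor category generated by abelian varieties is motivated [An96, Theorem 0.6.2].

Call a motive *CM* if it belongs to the tensor category generated by CM abelian varieties. By (H2), the monodromy invariants in $H^*(X_s^k)$ are the realization of a motive.

**Proposition 5.1.** Let $X/S$ be a family over $\mathbb Q$, and let $s\in S(\mathbb Q)$. Suppose that the invariants in $H^*(X_s^k)$ are CM for every $k$. Then there is a Galois number field $E$ with the following properties.

1. A sufficiently large prime is ordinary for $R^wf_*\mathbb Q$ if and only if it splits completely in $E$.
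2. If the fibre over some point of $S(\mathbb Q_\ell^{\rm ur})$ has good reduction, then $E$ is unramified at $\ell$.

*Proof.* For each $r$, let $\mathcal E_B$ be the endomorphism algebra of the local system $\bigwedge^r\mathbb H$. Its Mumford–Tate group is a torus $\mathcal T$, acting by algebra automorphisms. The subalgebra of Hodge classes is $\mathcal E_B^{\mathcal T}$. Let $\mathcal Z_r$ be the centre of this subalgebra.

Over $\mathbb C$, the action of $\mathcal T$ on each simple factor $\operatorname{End}(M_\alpha)$ comes from a weight decomposition $M_\alpha=\bigoplus_\chi M_{\alpha,\chi}$. Thus
$$\mathcal E_B^{\mathcal T}\otimes\mathbb C=\prod_{\alpha,\chi}\operatorname{End}(M_{\alpha,\chi}).$$
It follows that $\mathcal Z_r$ is an étale algebra and that the primitive idempotents of $\mathcal Z_r\otimes\mathbb C$ form a pure decomposition.

All elements of $\mathcal Z_r$ are motivated. Choose a Galois field $K/\mathbb Q$ large enough to define them, to split every $\mathcal Z_r$, and for Lemma 2.1 to apply. De Rham realization embeds $\mathcal Z_r\otimes K$ in $\mathcal E$. Its primitive idempotents $e_\lambda$ are indexed by $\lambda\in\operatorname{Hom}(\mathcal Z_r,K)$, and
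$$(1\otimes\gamma)e_\lambda=e_{\gamma\lambda}\qquad\text{for }\gamma\in\Gamma=\operatorname{Gal}(K/\mathbb Q).$$

For almost all $v$, the $\sigma$-linear map $\phi_s$ commutes with $\mathcal Z_r$. It therefore permutes the $e_\lambda$ by $\mathrm{Frob}_v$. Define the subgroup
$$\Gamma_0=\{\gamma\in\Gamma:\ m_{\gamma\lambda}=m_\lambda\text{ for all }r\text{ and }\lambda\}.$$
By Corollary 3.3, $v$ is ordinary if and only if $\mathrm{Frob}_v\in\Gamma_0$.

The family is defined over $\mathbb Q$, so ordinarity depends only on the prime below $v$. By Chebotarev, $\Gamma_0$ is normal. Thus $E=K^{\Gamma_0}$ satisfies (1).

For (2), let $\gamma$ lie in an inertia group at $\ell$, and take a prime $\ell'\ne\ell$. The étale realization of $\mathcal Z_r$ lies in
$$H^0\big(S_{\overline{\mathbb Q}},\ \operatorname{End}\textstyle\bigwedge^rR^wf_*\mathbb Q_{\ell'}\big).$$
This space embeds, equivariantly for inertia, in the stalk at the given point. Inertia acts trivially there by good reduction.

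So $\gamma$ fixes the motivated cycles in $\mathcal Z_r$, and hence their de Rham realizations. Its natural semilinear action on de Rham cohomology therefore sends $e_\lambda$ to $e_{\gamma\lambda}$. That action preserves the Hodge filtration. Hence $m_{\gamma\lambda}=m_\lambda$, and $\gamma$ acts trivially on $E$. ∎

## 6. Toric hypersurfaces and exponential sums

### Toric families have CM invariants

Let $B\subset\mathbb Z^n$ be finite, and put $Q=\operatorname{conv}B$ and $T=\mathbb G_m^n$. Choose a smooth projective toric compactification $\mathbb P$ of $T$ whose fan refines the normal fan of $Q$.

A Laurent polynomial $h=\sum_{b\in B}c_bx^b$ is *nondegenerate* if, for every face $\theta$ of $Q$, the face polynomial $h_\theta$ defines a smooth, possibly empty, hypersurface in $T$. In that case the closure $\overline Z\subset\mathbb P$ of $Z=\{h=0\}$ is smooth and transverse to all orbits.

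Let $S_B\subset\mathbb G_m^B$ be the nondegenerate locus. The varieties $\overline Z$ form a family over $S_B$, defined over $\mathbb Q$.

**Lemma 6.1.** This family satisfies the hypothesis of Proposition 5.1.

*Proof.* We degenerate to quotients of Fermat varieties. Fix $s=(c_b)\in S_B(\mathbb Q)$ and $k\ge1$.

Choose general integers $\omega_b$. For each $\xi\in\mathbb R^n$ and $a>0$, the points $b$ that minimize $\langle\xi,b\rangle+a\omega_b$ are then affinely independent. Put
$$h_t=\sum_bc_bt^{\omega_b}x^b,$$
and let $C\subset\mathbb G_m$ be the open set where $h_t$ is nondegenerate. It contains $t=1$.

Choose a smooth projective toric compactification $\mathbb V$ of $T^k\times\mathbb G_m$ that maps to $\mathbb P\times\dots\times\mathbb P\times\mathbb P^1$. Require its fan to refine the normal fans of the $k$ polynomials $h_t(x^{(i)})$. These polynomials extend to sections of the corresponding toric line bundles. Let $Y\subset\mathbb V$ be their common zero scheme.

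Let $O$ be an orbit, and let $(\xi_1,\dots,\xi_k,a)$ lie in the relative interior of its cone. Then $Y\cap O$ is defined by the corresponding initial forms.

If $a=0$, these are face polynomials of $h_t$ in disjoint sets of variables. So $Y$ is smooth and projective over $C$.

If $a>0$, the orbit lies over $t=0$. Divide each initial form by one of its monomials. The resulting nonconstant monomials, taken over all $k$ forms, are linearly independent characters of $O$. So $Y\cap O$ is empty or is the preimage of a product of hyperplanes under a surjection of tori. In particular, $Y$ is smooth along $t=0$ and transverse to the orbits there.

Over $\overline{\mathbb Q}$, each nonempty stratum over $t=0$ is thus a torus times a finite diagonal quotient of a product of Fermat hypersurfaces
$$\{1+z_1^N+\dots+z_m^N=0\}\subset\mathbb G_m^m .$$

Projective Fermat varieties have CM motives [SK79]. The motivic Euler characteristic is additive and multiplicative, and takes a finite quotient of a smooth projective variety to the invariant part of its motive [BN98]. By inclusion–exclusion over coordinate hyperplanes, each of the strata above has Euler characteristic in the subgroup generated by CM motives.

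The reduced irreducible components $Y_{0,j}$ of the fibre $Y_0$ are smooth and projective, and their connected strata are components of the strata above. Semisimplicity, applied to the intersections of $Y$ with the toric divisors over $0$, shows that their motives are CM.

Take a smooth projective compactification $\overline Y$ of $Y|_{C\cup\{0\}}$. Suppose a class in $H^*(\overline Y)$ vanishes on every $Y_{0,j}$. It then vanishes on $Y_0$ by [De74, 8.2.7]. By proper base change it vanishes on nearby fibres, and hence on $Y_1$.

By (H2), the $\pi_1(C)$-invariants of $H^*(Y_1)$ are therefore a subquotient of $\bigoplus_jH^*(Y_{0,j})$. So they are CM.

Finally, $Y_t\to\overline Z_t^{\,k}$ is a surjection of smooth projective varieties for $t\in C$. It is injective on cohomology and compatible with monodromy. Thus the $\pi_1(S_B)$-invariants of $H^*(\overline Z_s^{\,k})$ embed in a CM motive. ∎

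### Passage to the compactification

A Laurent polynomial that is nondegenerate in the sense of [AS89] is called *ordinary* if the Newton polygon of its exponential sum equals its Hodge polygon. We use two theorems of Wan [Wa93, Wa04].

**(W1) Facial decomposition.** Such a polynomial is ordinary if and only if its restrictions to all facets not containing $0$ are ordinary.

**(W2) Boundary decomposition.** If $x_0h$ is ordinary, then so is $x_0h_\theta$ for every face $\theta$ of $Q$. Here $x_0h_\theta$ is regarded on the torus of dimension $\dim\theta+1$ determined by that face.

For an orbit closure $V\subset\mathbb P$, put $\overline Z_V=\overline Z\cap V$. This is again a compactified toric hypersurface. Its support is a translate of $B\cap\theta$ for some face $\theta$, and a general $h$ gives a general member of the corresponding family.

**Lemma 6.2.** Suppose $\dim Q=n$ and $p$ is sufficiently large. Let $h$ be nondegenerate over $\mathbb F_q$. Then $x_0h$ is ordinary if and only if the Newton and Hodge polygons of every $\overline Z_V$ agree in every degree.

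*Proof.* Lift $h$ to $W(\mathbb F_q)$. For a union $Y$ of strata of $\overline Z$, define
$$\nu(Y)=\sum_j(-1)^j\sum_{a\text{ slope of }H_c^j}z^a,\qquad \eta(Y)=\sum_{i,j}(-1)^j\dim\operatorname{gr}_F^iH_c^j\cdot z^i .$$
The first is determined by the zeta function of the special fibre. The second is computed in characteristic zero. Both are additive and multiplicative, and they agree on tori. Call $Y$ *balanced* if $\nu(Y)=\eta(Y)$.

For a nontrivial additive character $\psi$, summation over the torus gives
$$\sum_{x_0,x}\psi(x_0h(x))=q\,\#Z(\mathbb F_q)-(q-1)^n,$$
and likewise over all extensions. The formula of Danilov and Khovanskii [DK86] is
$$z\,\eta(Z)-(z-1)^n=(-1)^{n+1}(1-z)^{n+1}\sum_{j\ge0}\#(jQ\cap\mathbb Z^n)z^j .$$
Together they show that $x_0h$ is ordinary exactly when $Z$ is balanced.

Each stratum of $\overline Z$ is a torus times the hypersurface of a face polynomial. By (W2) and additivity, $x_0h$ is therefore ordinary exactly when every $\overline Z_V$ is balanced.

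It remains to show that this forces equality of polygons in each degree. Use induction on $\dim V$, and put $m=\dim\overline Z_V$. The open stratum of $\overline Z_V$ is smooth and affine, so its $H_c^j$ vanishes for $j<m$. By the long exact sequence and [De74, 8.2.7], the map
$$H^j(\overline Z_V)\longrightarrow\bigoplus_{V'}H^j(\overline Z_{V'})$$
is injective for $j<m$, where $V'$ runs over the toric divisors of $V$.

This is a morphism of weakly admissible filtered $\phi$-modules. These form an abelian category in which morphisms are strict and Newton polygons lie on or above Hodge polygons [Fo79]. The target has equal polygons by induction. Applying (P) to the source and cokernel shows that the source does too.

Duality handles $j>m$. Balancedness then handles $j=m$. ∎

### Reduction of exponential sums to hypersurfaces

Let $\delta$ be a facet of $\Delta$ not containing $0$, at lattice distance $D_\delta$ from $0$. In suitable coordinates, a polynomial supported on $\delta$ has the form $y^{D_\delta}g(x)$, with $x\in\mathbb G_m^{n-1}$.

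**Lemma 6.3.** Let $p$ be sufficiently large, and let $g$ and $c_0$ be general over $\overline{\mathbb F}_p$. Then $y^{D_\delta}g$ is ordinary if and only if both of the following hold:

- $p\equiv1\pmod{D_\delta}$;
- $x_0(c_0+y^{D_\delta}g)$ is ordinary.

*Proof.* Work over a field $\mathbb F_q$ with $D_\delta\mid q-1$. Let $\chi$ be the $-(q-1)/D_\delta$ power of the Teichmüller character. Then
$$\sum_{y,x}\psi(y^{D_\delta}g(x))=\sum_{j=0}^{D_\delta-1}\Sigma_j,\qquad\Sigma_j=\sum_{y,x}\chi(y)^j\psi(yg(x)).$$

Let $\mathrm{NP}_j$ be the Newton polygon of $\Sigma_j$. Let $\mathrm{HP}_j$ consist of those slopes of $\mathrm{HP}(\operatorname{conv}(0,\delta))$ that are congruent to $j/D_\delta$ modulo $\mathbb Z$. The twisted Hodge bound [AS93] says that these polygons have the same length, and that $\mathrm{NP}_j$ lies on or above the average of the $\mathrm{HP}_{p^ij}$ over the orbit of $j$. Consequently,
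$$\widehat{\mathrm{NP}}_j\le\operatorname{avg}_i\widehat{\mathrm{HP}}_{p^ij}. \tag{6.1}$$

Suppose $y^{D_\delta}g$ is ordinary. Summing (6.1) over $j$ gives an equality, so each instance is an equality.

Let $a_j$ be the least slope of $\mathrm{HP}_j$. The left side of (6.1) vanishes for $c\le\operatorname{avg}_ia_{p^ij}$. The right side is positive for $c>\min_ia_{p^ij}$. Hence $a_{pj}=a_j$. Since $a_j\equiv j/D_\delta\pmod{\mathbb Z}$, this forces $p\equiv1\pmod{D_\delta}$.

Now assume that congruence. Then $\mathrm{NP}_j\ge\mathrm{HP}_j$. By (P), $y^{D_\delta}g$ is ordinary exactly when equality holds for all $j$. Also,
$$\sum_{x_0,y,x}\psi\big(x_0(c_0+y^{D_\delta}g)\big)=\sum_jG_j\Sigma_j,\qquad G_j=\sum_{x_0}\chi(x_0)^{-j}\psi(c_0x_0).$$
This identity is compatible with field extension by Hasse–Davenport. By Stickelberger, $G_0$ is a unit and $\operatorname{ord}_qG_j=1-j/D_\delta$ for $j>0$.

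Counting lattice points shows that the Hodge slopes of $x_0(c_0+y^{D_\delta}g)$ are the exponents of
$$(1-z)^n\sum_{u\in\mathbb R_{\ge0}\delta\cap\mathbb Z^n}z^{\lceil\mathrm{wt}(u)\rceil}.$$
So passing to this polynomial shifts the slopes of $\mathrm{NP}_j$ and of $\mathrm{HP}_j$ by the same amount. A second application of (P) finishes the proof. ∎

### Proof of Theorem C

For each facet $\delta$ not containing $0$, take
$$B=\{0\}\cup(\delta\cap\mathbb Z^n).$$
By Lemma 6.1, Proposition 5.1 applies to each family $\overline Z_V$ in each degree. Let $E_\Delta$ be the compositum of $\mathbb Q(\zeta_D)$ and the finitely many resulting fields.

The integer $D$ is the least common multiple of the $D_\delta$. By (W1) and Lemmas 6.2 and 6.3, a sufficiently large prime is ordinary for $\Delta$ if and only if it splits completely in $E_\Delta$.

By Wan's theorem recalled in §1, every large prime $p\equiv1\pmod{D^*(\Delta)}$ is ordinary. Chebotarev then gives $E_\Delta\subset\mathbb Q(\zeta_{D^*(\Delta)})$. So $E_\Delta$ is abelian.

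Let $\ell\nmid I$, and let $\theta$ be a face of $\operatorname{conv}B$. The differences of points of $B\cap\theta$ generate a subgroup of index prime to $\ell$ in its saturation. Indeed, for a positive-dimensional face containing $0$, the quotient is one of the groups defining $I$. For a face contained in $\delta$, it embeds in such a group.

Thus, in characteristic $\ell$, singularity of $h_\theta=0$ at a given point of the $(\dim\theta)$-dimensional torus imposes $\dim\theta+1$ independent linear conditions on the coefficients. A dimension count shows that a general $h$ over $\overline{\mathbb F}_\ell$ is nondegenerate.

Lift such an $h$ to $\mathbb Z_\ell^{\rm ur}$. All the $\overline Z_V$ then have good reduction. By Proposition 5.1(2), and since $\ell\nmid D$, the field $E_\Delta$ is unramified at $\ell$.

Its conductor therefore divides a power of $I$. In particular, $E_\Delta=\mathbb Q$ when $I=1$. ∎
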